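# On asymptotic stability in energy space of moving ground states of NLS in 1D

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider orbitally stable ground states of the translation invariant NLS on the line, with any finite number of internal modes, under spectral hypotheses and the Fermi Golden Rule. The perturbation need not be even or spatially decaying. We prove that, for a dense $G_\delta$ set of data in an $H^1$ neighborhood of the ground state, the solution converges in $H^1$ to a moving ground state plus a free wave. For all data in the neighborhood the same holds up to a remainder whose amplitude and kinetic energy relative to the soliton tend to zero. This remainder can retain positive mass.

## §1 Introduction

We study solutions, with no symmetry assumption, of
$$iu_t+u_{xx}+\beta(|u|^2)u=0,\qquad u(0)=u_0\in H^1(\mathbb R).\tag{1.1}$$
Our hypotheses are the following.

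- **(H1)** $\beta\in C^\infty(\mathbb R,\mathbb R)$ and $\beta(0)=\beta'(0)=0$.
- **(H2)** For $\omega$ in an open interval $\mathcal O\subset(0,\infty)$, the equation $\phi''-\omega\phi+\beta(\phi^2)\phi=0$ has a $C^1$ family of positive even solutions $\phi_\omega\in H^1$.
- **(H3)** $\frac d{d\omega}\|\phi_\omega\|_{L^2}^2>0$ in $\mathcal O$.
- **(H4)** The eigenvalues on $L^2(\mathbb R,\mathbb C^2)$ of the linearization $H_\omega$ (see §2) are $0$ and simple eigenvalues $\pm\lambda_j(\omega)$, with $0<\lambda_1<\dots<\lambda_M<\omega$ and $M\ge0$. The equations $(H_\omega\mp\omega)R=0$ have no nonzero bounded solutions.

Fix $\omega_0\in\mathcal O$. If $M\ge1$ we also assume, at $\omega_0$:

- **(H5)** $N\lambda_1<\omega_0<(N+1)\lambda_1$ for some $N\in\mathbb N$, and $\alpha\cdot\lambda\notin\{0,\omega_0\}$ for all $\alpha\in\mathbb Z^M$ with $0<\sum|\alpha_j|\le2N+2$.
- **(H6)** The Fermi Golden Rule, Hypothesis 2.4 below.

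Set $\mathcal U_\epsilon=\{u_0:\inf_{\gamma,x_0}\|u_0-e^{i\gamma}\phi_{\omega_0}(\cdot-x_0)\|_{H^1}<\epsilon\}$.

**Theorem 1.1.** *Assume (H1)–(H6). There are $\epsilon_0,C>0$ such that the following holds for $0<\epsilon<\epsilon_0$.*

*(a) For every $u_0\in\mathcal U_\epsilon$ there are $\theta,y\in C^1(\mathbb R,\mathbb R)$ and $\omega_+,p_+,h_+$, with $|\omega_+-\omega_0|+|p_+|+\|h_+\|_{H^1}\le C\epsilon$, such that*
$$w(t)=u(t)-e^{i\theta(t)+ip_+(x-y(t))}\phi_{\omega_+}(x-y(t))-e^{it\partial_x^2}h_+$$
*satisfies $\|(\partial_x-ip_+)w(t)\|_{L^2}+\|w(t)\|_{L^\infty}\to0$ as $t\to+\infty$.*

*(b) The set $\mathcal G$ of the data for which*
$$\lim_{t\to+\infty}\|w(t)\|_{H^1}=0$$
*is a dense $G_\delta$ subset of $\mathcal U_\epsilon$, and it contains all even data in $\mathcal U_\epsilon$.*

Statement (a) determines $\omega_+,p_+,h_+$, and determines $w$ up to $o(1)$ in $H^1$. So $\mathcal G$ does not depend on any choice. An exceptional set in (b) is unavoidable:

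**Theorem 1.2.** *Under the same hypotheses, $\mathcal G\ne\mathcal U_\epsilon$ for every $\epsilon\in(0,\epsilon_0)$.*

Cuccagna [C1] proves convergence in $H^1$ for even data and one internal mode. In dimension 3, moving ground states are treated in [C2, B], using the Strichartz estimates of [Be]. The corresponding statement in dimension 1 is listed as an open problem in [CM1, Remark 1.4]. Theorems 1.1 and 1.2 show that it is true for generic data and false for some data.

The results known on the line without parity are of two kinds. Some require smallness in weighted spaces [BP, CG, L]. Others work in $H^1$ but give only local convergence [M, R]. Several of them allow a cubic term, which (H1) excludes. Decompositions into a free wave and a weakly localized part appear, for defocusing equations with a potential, in [SS]. As in [C1], the spectral conditions and the Fermi Golden Rule remain assumptions here. Genericity is meant in the sense of Baire.

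We describe the proof. Since the thresholds are not resonances, the soliton reflects slow waves. Its velocity converges with no rate, so it can push a slow wave forever. This wave is $w$, and it prevents the use of the global Strichartz estimates of [C1]. We prove that its limiting mass $\mu$ is upper semicontinuous in $u_0$. We then show that an arbitrarily small wave packet, sent from far away, changes the velocity of the soliton and detaches a definite portion of $w$. Hence $\mu$ is discontinuous wherever it is positive, and Baire's theorem gives (b).

We use the refined profiles of [CM2]. The virial argument is in the spirit of [KMM, M], and its combination with a linear estimate is in the spirit of [CM3]. The interaction Morawetz and bilinear identities come from [PV, CGT]. Lemma 3.5 is related to the long time Strichartz estimates of [D], and Lemma 2.2 is a variant of [C1, Lemma B.1].

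Our notation is as follows. We write $\|\cdot\|$ for the $L^2$ norm, $\langle f,g\rangle=\operatorname{Re}\int f\bar g$, and $(\cdot,\cdot)$ for the Hermitian product of $L^2(\mathbb R,\mathbb C^2)$. We set $\|f\|_{H^{j,k}}=\|\langle x\rangle^kf\|_{H^j}$, $L^{2,k}=H^{0,k}$ and $D=-i\partial_x$. The Fourier transform is unitary and $\sigma_1,\sigma_3$ are the Pauli matrices. We put $\Pi_d=\Pi(D/d)$, where $0\le\Pi\le1$ is smooth, even, equal to 1 on $[-1,1]$ and supported in $[-2,2]$. Finally $\chi_\pm(x)=\chi_+(\pm x)$, where $0\le\chi_+\le1$ is smooth, vanishes for $x\le1$ and equals 1 for $x\ge2$.

## §2 Linearization, modulation and set up

The conserved quantities are $Q(u)=\frac12\|u\|^2$, $P(u)=\frac12\langle Du,u\rangle$ and the energy $E$, with $E(0)=0$ and $E'(u)=-u_{xx}-\beta(|u|^2)u$.

**Theorem 2.1** ([We2, GSS]; see [C1, Theorem 2.1]). *If $\epsilon$ is small and $u_0\in\mathcal U_\epsilon$, then $u$ is global and $u(t)\in\mathcal U_{C\epsilon}$ for all $t$.*

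Such solutions are bounded, so no growth condition on $\beta$ is needed. We call them *small*. Reflection and Galilean boosts of size $O(\epsilon)$ preserve smallness, with a larger $C$. Differential identities below are computed for Schwartz data and extend to $H^1$ by continuous dependence.

The linearized equation is $i\eta_t=\mathcal L\eta$, where
$$\mathcal L=-\partial_x^2+\omega+W,\qquad W\eta=-\beta(\phi_\omega^2)\eta-\beta'(\phi_\omega^2)\phi_\omega^2(\eta+\bar\eta).$$
For $R=(\eta,\bar\eta)$ it becomes $iR_t=HR$. Here $H=H_\omega$ is $\sigma_3(-\partial_x^2+\omega)$ plus a real Schwartz matrix potential. The operator $\sigma_3H$ is selfadjoint and $\sigma_1H=-H\sigma_1$.

By [We1], the generalized kernel of $H$ is spanned by the vectors $(f,\bar f)$ with $f=i\phi_\omega,\ \phi_\omega',\ ix\phi_\omega,\ \partial_\omega\phi_\omega$. On its $\sigma_3$-orthogonal complement, $(\sigma_3HR,R)$ is equivalent to $\|R\|_{H^1}^2$, and $H$ is selfadjoint for this scalar product. Let $P_\pm$ be the spectral projections on $\pm[\omega,\infty)$, and let $P_d=1-P_+-P_-$. They are bounded on $H^1$ and mutually $\sigma_3$-orthogonal, and $P_-=\sigma_1P_+\sigma_1$. We choose real eigenfunctions $\xi_j=(\xi_{j1},\xi_{j2})$ for $\lambda_j$ with $(\sigma_3\xi_j,\xi_j)=1$. Each is even or odd.

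Let $\mathcal A$ be the finite set of minimal elements of $\{\alpha\in\mathbb N_0^M:\alpha\cdot\lambda(\omega_0)>\omega_0\}$. For $\alpha\in\mathcal A$ and $z\in\mathbb C^M$ put
$$Z_\alpha=z^\alpha,\qquad Z_{-\alpha}=\bar z^\alpha,\qquad \Lambda_{\pm\alpha}=\pm\alpha\cdot\lambda .$$
By (H5) these frequencies are distinct. Fix $a_0\in(0,\omega_0)$ larger than all the numbers $\lambda_j(\omega_0)$ and $2\omega_0-\Lambda_\alpha(\omega_0)$, $\alpha\in\mathcal A$. From now on $\omega$ is close to $\omega_0$. If $M=0$, all terms containing $z$ are absent. The next two lemmas are proved in the appendices.

**Lemma 2.2.** *Let $b$ be a rational function, bounded on $\{\operatorname{Re}\zeta\ge a_0\}$. Then $b(H)P_+-\operatorname{diag}(b(D^2+\omega),0)$ is bounded from $L^{2,-k}$ to $H^{1,k}$ for every $k$, locally uniformly in $\omega$.*

**Lemma 2.3.** *There are a smooth family $\phi[\omega,z]\in\mathcal S(\mathbb R)$, real functions $\lambda_j(\omega,z)=\lambda_j(\omega)+O(|z|^2)$, and real Schwartz vectors $G_\alpha(\omega)$, $\alpha\in\mathcal A$, with $P_dG_\alpha=0$, such that*
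$$\phi[\omega,z]=\phi_\omega+\sum_j(z_j\xi_{j1}+\bar z_j\xi_{j2})+O(|z|^2),\qquad P(\phi[\omega,z])=0,$$
$$\mathcal R:=E'(\phi)+\omega\phi-\sum_j\lambda_j(\omega,z)(z_j\partial_{z_j}-\bar z_j\partial_{\bar z_j})\phi=\mathcal R_0+O(|z||Z|).$$
*Here $\mathcal R_0=\sum_{\alpha\in\mathcal A}(z^\alpha G_{\alpha1}-\bar z^\alpha G_{\alpha2})$ and the remainders are measured in $\mathcal S$. Reflection in $x$ acts on the family by changing the signs of some of the $z_j$.*

**Hypothesis 2.4.** *At $\omega=\omega_0$, for no $\alpha\in\mathcal A$ does $(H-\Lambda_\alpha)R=G_\alpha$ have a solution in $H^2$.*

This says that each source $z^\alpha G_\alpha$ radiates. It plays the role of [C1, Hypothesis 4.2].

For $\pi=(\theta,y,\omega,p,z)$ let $\Phi[\pi]=e^{i\theta+ip(x-y)}\phi[\omega,z](x-y)$. By (H3) the matrix $\langle i\partial_j\Phi,\partial_k\Phi\rangle$, formed with the real derivatives in $\pi$, is invertible. By the implicit function theorem a small solution can be written as
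$$u=\Phi[\pi(t)]+r,\qquad \langle ir,\partial_j\Phi\rangle=0\ \text{ for all }j,\tag{2.1}$$
with $\pi\in C^1$ and $|\omega-\omega_0|+|p|+|z|+\|r\|_{H^1}\lesssim\epsilon$. The parameters are unique, $\theta$ being defined modulo $2\pi$. So they respect the symmetries, and they are continuous under weak $H^1$ convergence as long as $y$ stays bounded.

Write $r=e^{i\theta+ip(x-y)}\eta(x-y)$ and set
$$e_0=\|\eta\|_{L^{2,-3}}+|Z|,\qquad e=\|\eta_x\|_{L^{2,-1}}+\|\eta\|_{L^{2,-2}}+|Z|,\qquad \sigma=e+|z|.$$
We also put $V=\beta(|r|^2)$, $c=\dot y-2p$, and $\tilde\pi=(\omega+p^2,\,2p,\,0,\,0,\,-i\lambda_j(\omega,z)z_j)$.

**Lemma 2.5.** *We have $|\dot\pi-\tilde\pi|\lesssim(|z|+e_0)e_0$ and*
$$ir_t+r_{xx}+Vr=F,\tag{2.2}$$
$$i\eta_t+\eta_{xx}-ic\eta_x-(\Omega+\dot px)\eta+V(\cdot+y)\eta=\tilde F .\tag{2.3}$$
*Here $F=e^{i\theta+ip(x-y)}\tilde F(x-y)$ and $\Omega(t)=\omega+O(\sigma e)$ is real. For every $k$,*
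$$\|\tilde F\|_{L^{2,k}}\lesssim e_0,\qquad \|\tilde F-W\eta-\mathcal R_0\|_{H^{1,k}}\lesssim\sigma e .\tag{2.4}$$
*Moreover $Q(u)=Q(\Phi)+Q(r)$, $P(u)=pQ(\Phi)+P(r)$, and*
$$|\dot p|+\Big|\frac d{dt}Q(r)\Big|\lesssim e^2 .\tag{2.5}$$

*Proof.* Lemma 2.3 gives $E'(\Phi)=i\partial\Phi\cdot\tilde\pi+\mathcal R$, with $\mathcal R$ translated and boosted like $\Phi$. With $\mathfrak n(u)=\beta(|u|^2)u$, equation (2.2) follows with
$$F=\mathcal R-i\partial\Phi\cdot(\dot\pi-\tilde\pi)-[\mathfrak n(\Phi+r)-\mathfrak n(\Phi)-\mathfrak n(r)].$$
Differentiate the orthogonality conditions in time. Use the derivative in $\pi_j$ of the identity for $E'(\Phi)$ to eliminate $E''(\Phi)\partial_j\Phi$. The result is
$$\sum_k\big(\langle i\partial_k\Phi,\partial_j\Phi\rangle-\langle ir,\partial_j\partial_k\Phi\rangle\big)(\dot\pi-\tilde\pi)_k=\langle\mathcal R,\partial_j\Phi\rangle+\langle r,\partial_j\mathcal R\rangle+O(e_0^2).$$
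The first term on the right is $O(|z||Z|)$, because $P_dG_\alpha=0$. The second is $O(|z|e_0)$. This bounds $\dot\pi-\tilde\pi$.

Equation (2.3) is (2.2) in the moving frame, with $\Omega=\dot\theta-p\dot y+p^2$. Taylor's formula gives (2.4), since the bracket in $F$ vanishes at $\Phi=0$. The splitting of $Q$ and $P$ follows from (2.1). Finally (2.2) and (2.4) show that $Q(r)$ and $P(r)$ have derivatives $O(e^2)$, which gives (2.5). ∎

Put $G_{-\alpha}=-\sigma_1G_\alpha$, and freeze all coefficients at some $\omega_1=\omega_0+O(\epsilon)$. Then $R=(\eta,\bar\eta)$ and $Z$ solve the linear system
$$iR_t=HR+\sum_{\alpha\in\pm\mathcal A}Z_\alpha G_\alpha,\qquad i\dot Z_\alpha=\Lambda_\alpha Z_\alpha\tag{2.6}$$
up to errors $O(\sigma'e)$, where $\sigma'=\sigma+|\omega-\omega_1|+|p|$ and the first error is measured in $L^{2,-15}$. By (2.1), $\|P_dR\|\lesssim\epsilon e_0$.

## §3 Spacetime estimates

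Set $\zeta_A=(1+|x|/A)^{-1}$.

**Lemma 3.1.** *For every $\vartheta>0$ there is $A\ge1$ such that, for $\omega$ near $\omega_0$ and all $s\in\mathbb R$, $R\in H^1$ and $Z\in\mathbb C^{\pm\mathcal A}$,*
$$\|R\|_{L^{2,-3}}+|Z|\le\vartheta\|\zeta_AR_x\|+A\Big(\big\|(H-s)R+\textstyle\sum Z_\alpha G_\alpha\big\|_{H^{-1}(-A,A)}+\sum|(s-\Lambda_\alpha)Z_\alpha|+\|P_dR\|\Big).$$

*Proof.* By perturbation it suffices to take $\omega=\omega_0$. Suppose the inequality fails for $A=n$ and $(s_n,R_n,Z^n)$, with left side equal to 1. Then $R_n$ is bounded in $H^1_{loc}$ and $|R_n(x)|\lesssim\langle x\rangle^{3/2}$. Along a subsequence $R_n\to R$ in $L^{2,-3}$ and $Z^n\to Z$. The limit satisfies $(R,Z)\neq0$, $R_x\in L^2$ and $P_dR=0$.

If $|s_n|\to\infty$, division by $s_n$ gives $(R,Z)=0$. So we may assume $s_n\to s$, and then
$$(H-s)R+\sum Z_\alpha G_\alpha=0,\qquad (s-\Lambda_\alpha)Z_\alpha=0.$$
Each component $f$ of $R$ solves $f''=(\omega\mp s)f+$ a rapidly decreasing function. Since $f'\in L^2$, it is rapidly decreasing if $\omega\mp s\ne0$ and bounded otherwise.

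If $Z\ne0$, exactly one $Z_\alpha$ is nonzero and $s=\Lambda_\alpha$. This contradicts Hypothesis 2.4. If $Z=0$, then $R$ is an eigenfunction with $P_dR=0$, or a bounded solution at a threshold. This contradicts (H4). ∎

From now on let
$$b(s)=\prod_{\alpha\in\mathcal A}\frac{\Lambda_\alpha-s}{\Lambda_\alpha+s-2\omega},\qquad \mathfrak q(\eta)=\langle\mathcal L\eta,\eta\rangle-\omega(\sigma_3b(H)^2P_+R,R),$$
where $R=(\eta,\bar\eta)$. We have $b(\omega)=1$ and $|b|\le1$ on $[\omega,\infty)$. If $M\ge1$, then $1-b^2$ is positive on $(\omega,\infty)$ and has simple zeros at $\omega$ and at $\infty$. So
$$1-b(\xi^2+\omega)^2=m_0(\xi)^2,$$
where $m_0$ is a smooth odd symbol of order $-1$. If $M=0$, then $m_0=0$. By Lemma 2.2,
$$\mathfrak q(\eta)=\langle L(D)\eta,\eta\rangle+\mathfrak q_{loc}(\eta),\qquad L(\xi)=\xi^2+\omega m_0(\xi)^2\approx\xi^2,\tag{3.1}$$
where $\mathfrak q_{loc}$ is bounded on every $L^{2,-k}$.

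**Lemma 3.2.** *For $\eta\in H^1$ we have $\|\eta_x\|^2+\|\eta\|_{L^{2,-3}}^2\lesssim\mathfrak q(\eta)+C\|P_dR\|^2$.*

*Proof.* The form $\mathfrak q_+(U)=(\sigma_3(H-\omega)U,U)$ is nonnegative on the range of $P_+$. We have $P_-R=\sigma_1\overline{P_+R}$ and $b^2\le1$, so
$$\mathfrak q(\eta)\ge\mathfrak q_+(U)-C\|P_dR\|^2,\qquad U=P_+R.$$
The Cauchy–Schwarz inequality for $\mathfrak q_+$, applied to $U$ and $P_+f$ with $f\in H^1$, gives $\|(H-\omega)U\|_{H^{-1}}^2\lesssim\mathfrak q_+(U)$. Integration by parts gives $\|U_x\|^2\le\mathfrak q_+(U)+C\|U\|_{L^{2,-3}}^2$. Now apply Lemma 3.1 with $s=\omega$, $Z=0$ and $\vartheta$ small. ∎

In the rest of this section $u$ is a small solution. Let $\rho=|r|^2$, $j=j(r)=\operatorname{Im}(\bar rr_x)$ and $\Theta(\rho)=\int_0^\rho s\beta'(s)\,ds=O(\rho^3)$. From (2.2),
$$\rho_t+2j_x=2\operatorname{Im}(\bar rF),\qquad j_t+\partial_x\big(2|r_x|^2-\tfrac12\rho_{xx}-\Theta(\rho)\big)=\operatorname{Re}(\bar Fr_x-\bar rF_x).\tag{3.2}$$
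Let $a(x)=Ax/(A+|x|)$, so that $a'=\zeta_A^2$, and set $\mathcal V=\int a(x-y)(j-p\rho)\,dx$.

**Lemma 3.3.** *For a fixed large $A$ and every interval $I=[t_1,t_2]$,*
$$\int_Ie^2dt\lesssim|\mathcal V(t_2)-\mathcal V(t_1)|+\sup_I\sigma^2 .$$
*In particular $\int_{\mathbb R}e^2dt\lesssim\epsilon^2$.*

*Proof.* By (3.2),
$$\dot{\mathcal V}=\int a'\big(2|\eta_x|^2-\Theta(|\eta|^2)-c\,j(\eta)\big)-\frac12\int a'''|\eta|^2-\dot p\int a|\eta|^2+\langle\tilde F,2a\eta_x+a'\eta\rangle .$$
Put $\Xi=\|\zeta_A\eta_x\|$. Expanding $\int a'|\eta_x-\eta\operatorname{sgn}x/(A+|x|)|^2\ge0$ gives the Hardy inequality
$$2A^2\int(A+|x|)^{-4}|\eta|^2\le\Xi^2+2|\eta(0)|^2/A .$$
Since $a'''=6A^2(A+|x|)^{-4}-4\delta_0/A$, we get
$$2\Xi^2-\tfrac12\int a'''|\eta|^2\ge\tfrac12\Xi^2-|\eta(0)|^2.$$
We also have $|\eta(0)|^2\lesssim e_0(e_0+\Xi)$. Hence $e\lesssim e_0+\Xi$, by the Hardy inequality with $A=1$.

On the intervals $J$ where $2^iA\le A+|x|\le2^{i+1}A$ we use
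$$\|\eta\|_{L^6(J)}^6\lesssim\|\eta\|^4\big(\|\eta_x\|_{L^2(J)}^2+|J|^{-2}\|\eta\|_{L^2(J)}^2\big).$$
This bounds the term with $\Theta$ by $C\epsilon^4(\Xi^2+|\eta(0)|^2)$. The terms with $c$, $\dot p$ and $\tilde F$ are $O(\epsilon e_0\Xi)$, $O(A\epsilon^2e^2)$ and $O(e_0e)$ respectively; for the last one we use $|a|\le|x|$. So, for $A\epsilon^2$ small,
$$\dot{\mathcal V}\ge\tfrac14\Xi^2-C_1e_0^2,$$
with $C_1$ independent of $A$.

Next multiply $(R,Z)$ by $\min(1,\operatorname{dist}(t,\mathbb R\setminus I))$, take the Fourier transform in time, and apply Lemma 3.1 at each frequency. By (2.6) and Plancherel,
$$\int_Ie_0^2\le C\vartheta^2\int_I\Xi^2+C_A\epsilon^2\int_Ie^2+C_A\sup_Ie_0^2 .$$
Choose $\vartheta$ small in terms of $C_1$, then $A$, then $\epsilon$, and combine the two inequalities. ∎

Set $\nu(t)=\|\rho_x(t)\|$ and $\mathcal M=\iint\operatorname{sgn}(x-x')j(x)\rho(x')\,dx\,dx'$. By the Gagliardo–Nirenberg inequality and (H1),
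$$\|r\|_\infty^3\lesssim\epsilon\nu,\qquad \|V_x\|\lesssim\nu^{5/3},\qquad \|V_x\|\,\|r\|_\infty\lesssim\epsilon\nu^2 .\tag{3.3}$$

**Lemma 3.4.** *We have $\dot{\mathcal M}\ge\nu^2-C\epsilon^2e^2$. In particular $\int_{\mathbb R}\nu^2dt\lesssim\epsilon^4$.*

*Proof.* By (3.2) and the identity $\rho|r_x|^2-j^2=\rho_x^2/4$,
$$\dot{\mathcal M}=2\nu^2-2\int\rho\,\Theta(\rho)+O(\epsilon^2e^2).$$
By (3.3), $\int\rho^4\lesssim\epsilon^4\nu^2$. ∎

For a multiplier $m=m(D)$ with kernel $\check m$, let $c_m=\|x\check m\|_{L^1}$. Minkowski's inequality gives
$$\|[m,V]f\|\le c_m\|V_x\|\,\|f\|_\infty,\qquad \|[m,V]f\|_{L^1}\le c_m\|V_x\|\,\|f\| .\tag{3.4}$$
Hence $[m,V]r\in L^1_tL^2_x\cap L_t^{6/5}L^1_x$. We have
$$(i\partial_t+\partial_x^2+V)mr=mF-[m,V]r .\tag{3.5}$$
If $m$ is also bounded on $L^{2,\pm3}$, it follows that
$$\partial_t|mr|^2+2\partial_xj(mr)\in L^1(\mathbb R^2).\tag{3.6}$$

**Lemma 3.5.** *Let $0<d\le1$, and suppose $|\dot y|\le d$ on an interval $I$.*

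*(a) If $\chi(t)$ has Fourier support in $|\xi|\ge3d$, then $\int_I|\langle Vr,\chi\rangle|\,dt\le C_d\|\chi\|_{L^6(I,L^6\cap L^\infty)}$. The constant does not depend on $u$ or $I$.*

*(b) If $I=[t_0,\infty)$, then $1_{|D|\ge3d}\,e^{-it\partial_x^2}r(t)$ converges in $L^2$ as $t\to\infty$.*

*Proof.* *Step 1: the moving source.* Let $\chi_d\ge0$ be smooth, equal to 1 for $|\xi|\ge d$ and to 0 for $|\xi|\le3d/4$. For $t,t'\in I$, the kernel
$$\int e^{i\xi(y(t)-y(t'))-i\xi^2(t-t')}\chi_d(\xi)\,d\xi$$
is $O(|t-t'|^{-1/2})$. It is also $O_d(|t-t'|^{-2})$, because the derivative of the phase has size at least $\frac23|\xi||t-t'|$. Schur's test and Minkowski's inequality in $x-y$ give
$$\Big\|\int_{I'}e^{-it\partial_x^2}mF\,dt\Big\|\le C_d\|e\|_{L^2(I')}$$
for $I'\subset I$ and any multiplier $|m|\le1$ supported in $|\xi|\ge d$. By the Strichartz estimates and the Christ–Kiselev lemma [CK], the Duhamel integral of $mF$ obeys the same bound in $L^6(I'\times\mathbb R)$.

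*Step 2: a bilinear estimate.* Let $d\le\tau\le2d$ and $0<l\le d$. Take a smooth nondecreasing $\varrho$, equal to 0 on $(-\infty,0]$ and to 1 on $[1/4,\infty)$. Set
$$r_\pm=\varrho\Big(\frac{\pm D-\tau}l-\frac12\Big)r,\qquad r_0=r-\varrho\Big(\frac{|D|-\tau}l\Big)r .$$
For these multipliers, $c_m$ and the norms on $L^{2,\pm3}$ are $O(l^{-3})$. The same is true of the norm on $L^\infty$ of the last one.

By (3.6), the derivative of $\iint_{x>x'}|r_+(x)|^2|r_0(x')|^2$ equals $2\int j(r_+\bar r_0)\,dx$, up to a term of size $O(l^{-C})$ in $L^1_t$. The product $r_+\bar r_0$ has Fourier support in $\xi\ge l/4$. Arguing in the same way for $r_-$, we get $\|r_\pm r_0\|_{L^2_{t,x}}\lesssim l^{-C}$. By (3.3), $r_0^3\in L_t^2L_x^\infty\cap L^3_tL^2_x$. Therefore
$$\big\||r_0|^4r_\pm\big\|_{L^1_tL^2_x\cap L_t^{6/5}L_x^1}\lesssim l^{-C}.\tag{3.7}$$

*Step 3: iteration.* Suppose first that $I$ is compact, and put $Y(\tau)=\|1_{|D|>\tau}r\|_{L^6(I\times\mathbb R)}^6<\infty$. Multipliers of bounded variation are uniformly bounded on $L^6$. So
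$$\|r-r_0\|_{L^6}^6\lesssim Y(\tau),\qquad Y(\tau+l)\lesssim\sum_\pm\|r_\pm\|_{L^6}^6.$$
Split $I$ into at most $1+CY(\tau)$ intervals on which the $L^6$ norm of $r-r_0$ is below a small absolute constant. On each of them apply the Strichartz estimates to (3.5) for $r_\pm$. Use $|V|\lesssim|r-r_0|^4+|r_0|^4$, Step 1, (3.4), (3.7) and $\|r_\pm\|\lesssim\epsilon$. Summing sixth powers,
$$Y(\tau+l)\le C\epsilon^6(1+Y(\tau))+C_dl^{-C}\le\tfrac12Y(\tau)+C_d'l^{-C}.$$
We iterate along $\tau_i=d+d\gamma^i$, where $\gamma^C=3/4$. This gives $Y(2d)\le C_d$. The bound extends to any $I$ by monotone convergence.

Finally take $\tau=2d$ and $l=d$. The multiplier $m$ defining $r_++r_-$ equals 1 for $|\xi|\ge3d$. By the above, $m(Vr)=Vmr+[m,V]r$ is bounded by $C_d$ in $L^{6/5}_{t,x}+(L^1_tL^2_x\cap L^{6/5}_tL^1_x)$. This gives (a). Together with Step 1 and the Strichartz estimates it gives (b). ∎

## §4 Proof of Theorem 1.1

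Theorem 1.1 is contained in the following statement.

**Theorem 4.1.** *Part (a) of Theorem 1.1 holds, and $\mu(u_0)=\lim_{t\to\infty}\|w(t)\|^2$ exists. Moreover:*

1. *$\mu(u_0)=0$ if $u_0$ is even;*
2. *$\omega_+$ and $p_+$ are continuous on $\mathcal U_\epsilon$, and $\mu$ is upper semicontinuous;*
3. *$\mu$ is continuous at $u_0$ if and only if $\mu(u_0)=0$.*

Indeed $\mathcal G=\{\mu=0\}$, and the continuity points of a semicontinuous function on a Baire space form a dense $G_\delta$ set.

### §4.1 The asymptotic decomposition

By Lemma 3.3 and (2.5), $p$, $Q(r)$ and $Q(\Phi)$ converge. The function $e_0$ is square integrable and uniformly continuous, so $e_0\to0$. Since $\mathcal A$ contains a multiple of each basis vector, $z\to0$. By (H3), $\omega\to\omega_+$, and by Lemma 2.5, $\dot y\to2p_+$. After a boost we assume $p_+=0$.

By Lemma 3.5(b), $e^{-it\partial_x^2}r$ converges weakly in $H^1$ to some $h_+$, and strongly in $L^2$ on each set $|\xi|\ge d>0$. To control high frequencies take $m=\partial_x(1-\Pi_k)$ with $k\ge1$. Then $[m,V]r=V_xr-[\partial_x\Pi_k,V]r$. By (3.3)–(3.5),
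$$\Big|\frac d{dt}\|mr\|^2\Big|\lesssim e^2+\nu^2,$$
uniformly in $k$. Hence $\sup_{t\geq0}\|mr(t)\|\to0$ as $k\to\infty$.

It follows that $w=r-e^{it\partial_x^2}h_+$ satisfies $\|w_x\|\to0$, and so $\|w\|_\infty\to0$. Also $\|w\|^2\to\mu=\lim\|r\|^2-\|h_+\|^2$. This $w$ differs from that of Theorem 1.1 by $o(1)$ in $H^1$, so (a) is proved.

Next we show that, for every $\gamma>0$,
$$\int_{|x|>\gamma T}|w(T)|^2dx\to0\qquad(T\to\infty).\tag{4.1}$$
Integrate (3.6), with $m=\Pi_d$, against $1-\Pi(2x/\gamma T)$ over $[t_0,T]$. Use $\|j(\Pi_dr)\|_{L^1}\lesssim d$, and let $T\to\infty$ and then $t_0\to\infty$. This gives
$$\limsup_{T\to\infty}\int_{|x|>\gamma T}|\Pi_dr(T)|^2\lesssim d/\gamma.$$
Since $\limsup\|w-\Pi_dr\|\le\|\Pi_dh_+\|$, we get (4.1) by letting $d\to0$.

Define the measure $\mathfrak m=|\hat h_+|^2d\xi+\mu\,\delta_{p_+}$. Recall that
$$e^{it\partial_x^2}f=(2it)^{-1/2}e^{ix^2/4t}\hat f(x/2t)+o_{L^2}(1).\tag{4.2}$$
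By (4.1) and (4.2), in the variable $\xi=x/2t$ the measure $\rho\,dx$ converges weakly to $\mathfrak m$, and $j\,dx$ converges in $L^1$ to $\xi|\hat h_+|^2d\xi$. Hence, in any Galilean frame,
$$\mathcal V(\infty)=A\!\int|\xi-p_+|\,d\mathfrak m,\qquad \mathcal M(\infty)=\frac12\iint|\xi-\xi'|\,d\mathfrak m\,d\mathfrak m,\qquad p_+Q(u)=P(u)-\frac12\int(\xi-p_+)\,d\mathfrak m.\tag{4.3}$$
The masses $Q_\pm=\int\chi_\pm(x-y)^2\rho\,dx$ on the two sides of the soliton satisfy
$$|\dot Q_\pm|\lesssim e^2,\qquad Q_\pm(\infty)=\int_{\pm(\xi-p_+)>0}|\hat h_+|^2+\mu_\pm,\tag{4.4}$$
where $\mu_\pm=\lim\|\chi_\pm(\cdot-y)w\|^2$ and $\mu_++\mu_-=\mu$.

*Proof of Theorem 4.1(1).* For even data $y=p=0$. The odd extension $v$ of $\chi_+r$ solves $iv_t+v_{xx}+Vv=f$, with $f$ odd and $\|f\|_{L^2_tL^{2,2}}\lesssim\epsilon$. For odd $g$, Plancherel in time gives $\|e^{it\partial_x^2}g(x)\|_{L^2_t}\lesssim|x|^{1/2}\|g\|$. By duality, [CK] and the Strichartz estimates,
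$$\|r\|_{L^6}\lesssim\epsilon+\|v\|_{L^6}\lesssim\epsilon+\|r\|_{L^6}^5$$
on $[0,T]\times\mathbb R$, for every $T$. So $r\in L^6_{t,x}$ and $v$ scatters in $L^2$. By (4.2) the measure $\mathfrak m$ has no atom, that is, $\mu=0$. ∎

### §4.2 Nonlinear estimates for perturbed solutions

Fix a small solution $u$ with $p_+=0$. Denote its remainder in (2.1) by $r^0$, and its asymptotic data by $h=h_+$, $\omega_1=\omega_+$, $\mu$ and $\mathfrak m$. Let $g\in\mathcal S$ with $\|g\|_{H^1}\le\epsilon$; the case $g=0$ is allowed. Put
$$g_n=e^{in\partial_x^2}g(\cdot+n^2)\quad\text{or}\quad g_n=e^{in\partial_x^2}g(\cdot-n^2).$$
We say that the packet is on the left, respectively on the right. Let $u_n$ be solutions with $u_n(0)-u(0)-g_n\to0$ in $H^1$. Denote their asymptotic data by $h_n,p_n,\mu_n,\mathfrak m_n$. From now on $r,y,p,e,\dots$ refer to $u_n$, and $o(1)$ refers to $n\to\infty$.

We have $e^{it\partial_x^2}g_n\to0$ in $W^{1,\infty}$, uniformly in $t\ge0$. So $u+e^{it\partial_x^2}g_n$ solves (1.1) up to an error tending to 0 in $L^1_{loc}H^1$. By Gronwall's inequality it differs from $u_n$ by $o(1)$ in $H^1$ on compact time intervals. Choose $t_n\to\infty$, with $t_n\le n$, so slowly that
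$$\|r(t_n)-r^0(t_n)-e^{it_n\partial_x^2}g_n\|_{H^1}+\|r^0(t_n)\|_{H^1(|x|>n)}\to0,\tag{4.5}$$
and the parameters of $u_n$ and $u$ at time $t_n$ differ by $o(1)$. Let $I_n=[t_n,\infty)$. After passing to a subsequence, the limits
$$X=\lim\int_{I_n}e^2,\qquad J=\lim\int_{I_n}\nu^2,\qquad \sigma_*=\lim\sup_{I_n}\sigma$$
exist. By Lemma 2.5 and $Q(\Phi)=Q(\phi_\omega)+O(|z|^2)$, on $I_n$ we have
$$|p|+|\dot y|+|\omega-\omega_1|\le C_0(X+\sigma_*^2)+o(1).\tag{4.6}$$

Call $d_0\le1$ *admissible* if $d_0>C_0(X+\sigma_*^2)$. For such $d_0$ and large $n$ we have $|\dot y|\le d_0$ and $|y|\le d_0t$ on $I_n$.

**Lemma 4.2.** *If $\hat f\in C_c^\infty(|\xi|>4d_0)$, then $\sup_{I_n}|\langle r(t),e^{it\partial_x^2}f\rangle-\langle h,f\rangle|\to0$. In particular $\hat h_n\rightharpoonup\hat h$ in $L^2(|\xi|>4d_0)$.*

*Proof.* Let $\chi=e^{it\partial_x^2}f$. The claim holds at $t_n$ by (4.5), and $\frac d{dt}\langle r,\chi\rangle=\langle iVr-iF,\chi\rangle$. The first term contributes $o(1)$, by Lemma 3.5(a) and $\|\chi\|_\infty\lesssim t^{-1/2}$. So does the second, because $\chi$ decays rapidly in $|x|\le4d_0t$. ∎

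Put $\kappa=\|1_{|D|\le4d_0}h\|+\epsilon d_0$, so that $\kappa\lesssim\epsilon$. Approximating $1_{|D|>4d_0}h$ in $H^1$, choose $h_0$ with $\hat h_0\in C_c^\infty(|\xi|>4d_0)$ and
$$\|h-h_0\|\le\kappa,\qquad \|D(h-h_0)\|\le4\kappa d_0 .$$
Set $\psi=e^{it\partial_x^2}h_0$, $w_n=r-\psi$ and $f_n=h_n-h_0$. Define
$$K=\limsup_n\,\sup_{I_n}\big(\|\partial_xw_n\|^2+\sigma^2\big),\qquad \Gamma^\pm=\limsup_n\int_{\pm(\xi-p_n)>0}|\xi-p_n||\hat f_n|^2d\xi ,$$
and $\Gamma=\Gamma^++\Gamma^-$. By weak lower semicontinuity $\limsup\|Df_n\|^2\le K$. Hence
$$\Gamma\lesssim\epsilon K^{1/2}+\epsilon^2d_0.\tag{4.7}$$

**Lemma 4.3.** *For every admissible $d_0$:*

*(a) $K\lesssim\|g_x\|^2+\epsilon^2d_0^2+(\sigma_*+X)(X+\sigma_*^2)+J^2$;*

*(b) $X\lesssim\Gamma+\epsilon^2d_0+\|g\|\|g_x\|+\sigma_*^2$;*

*(c) $J\lesssim\epsilon^2(\Gamma+d_0+\|g\|\|g_x\|)+\|g\|^2\|h\|_{H^1}^2$;*

*(d) $\liminf p_nQ(u_n)\ge P(g)-\frac12\Gamma^+-C\epsilon^2d_0$.*

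*Proof of (a).* Freeze the coefficients at $\omega_1$. Put $b_\alpha(s)=b(s)/(s-\Lambda_\alpha)$. Lemma 2.2 applies to $b_\alpha$, because $b$ vanishes at the positive $\Lambda_\alpha$. Let
$$R'=b(H)P_+R+\sum_{\alpha\in\pm\mathcal A}Z_\alpha b_\alpha(H)P_+G_\alpha .$$
The linear system (2.6) implies $iR'_t=HR'$, so it conserves $(\sigma_3R',R')$. With $B=b(D^2+\omega_1)$, Lemma 2.2 gives
$$(\sigma_3R',R')=\|B\eta\|^2+\ell(\eta,Z).$$
Here $\ell$ is a quadratic form whose gradient in $\eta$ is bounded in $H^{1,k}$ by $C_k(\|\eta\|_{L^{2,-k}}+|Z|)$.

For $u_n$ put $\mathcal N=\|Br\|^2+\ell(\eta,Z)$. Then
$$\dot{\mathcal N}=2\langle B^2r,iVr\rangle-2\langle B^2r,iF\rangle+d\ell(\eta,Z)[\eta_t,\dot Z].$$
The last two terms cancel if we replace $B^2r$ and $F$ by $B^2\eta$ and $W\eta+\mathcal R_0$, and replace $\eta_t,\dot Z$ by their values in (2.6). These terms are localized, so by (2.4) the replacement costs $O(\sigma'e^2)$.

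The first term equals $-2\langle m_0r,i[m_0,V]r\rangle$. Write $m_0r=m_0w_n+m_0\psi$. We have $\|m_0w_n\|\lesssim\|\partial_xw_n\|$ and $\|m_0\psi\|_{L^6(I_n,L^\infty)}\to0$. By (3.3), (3.4) and (4.6),
$$\operatorname{osc}_{I_n}\mathcal N\lesssim(\sigma_*+X)X+\epsilon JK^{1/2}+o(1).\tag{4.8}$$

Now expand the conserved quantity $S=E+\omega_1Q$. By (2.1), $\langle S'(\Phi),r\rangle=\langle\mathcal R,r\rangle=O(\sigma^3)$. Also $\phi_{\omega_1}$ is a critical point of $S$, and $\partial_\omega\phi_\omega$ is $\mathcal L$-orthogonal to the internal modes. With (3.1) this gives
$$2S(u_n)-2S(\phi_{\omega_1})-\omega_1\mathcal N=\sum\lambda_j|z_j|^2+\langle L(D)r,r\rangle+\mathfrak q_{loc}(\eta)+O\big(\|r\|_{L^6}^6+\sigma'\sigma^2+|\omega-\omega_1|^2+p^2\big).$$
The mass of $r$ has cancelled. By Lemma 4.2, the difference $\langle L(D)r,r\rangle-\langle L(D)w_n,w_n\rangle$ is constant on $I_n$ up to $o(1)$. Moreover $\|r\|_{L^6}^6\lesssim\epsilon^4\|\partial_xw_n\|^2+o(1)$.

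The function $\tilde w=e^{-i\theta}w_n(\cdot+y)$ differs from $\eta$ by $O(|p|e)+o(1)$ in $L^{2,-3}$. Therefore the oscillation on $I_n$ of
$$\mathfrak q(\tilde w)+\sum\lambda_j|z_j|^2$$
is at most $C\big((\sigma_*+X)(X+\sigma_*^2)+\epsilon JK^{1/2}+\epsilon^4K\big)+o(1)$.

At $t_n$ this quantity is $\lesssim\|g_x\|^2+\epsilon^2d_0^2+o(1)$, by (4.5) and §4.1. By Lemma 3.2 and the Hardy inequality, it controls $\|\partial_xw_n\|^2+\sigma^2$ up to $C(\epsilon^2\sigma^2+p^2)+o(1)$. Absorbing the small multiples of $K$ gives (a).

*Proof of (b)–(d).* We have
$$|\hat h_n|^2-|\hat h|^2=|\hat f_n|^2-|\hat h-\hat h_0|^2+2\operatorname{Re}\big((\hat h_n-\hat h)\overline{\hat h_0}\big).$$
Let $\Psi$ be 1-Lipschitz with $\Psi(0)=0$. The functions $\Psi\hat h_0$ form a compact subset of $L^2$. So Lemma 4.2 gives, uniformly in $\Psi$,
$$\int\Psi\,d(\mathfrak m_n-\mathfrak m)=\int\Psi(\xi-p_n)|\hat f_n|^2d\xi+O(\epsilon^2d_0)+o(1).\tag{4.9}$$
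By (2.5) and (4.5),
$$\mathfrak m_n(\mathbb R)-\mathfrak m(\mathbb R)=\|g\|^2+O(X)+o(1).\tag{4.10}$$

The two pieces of $r(t_n)$ in (4.5) are asymptotically disjoint in space. So $\mathcal V(t_n)$ equals the limit of $\mathcal V$ for $u$, up to $O(\|g\|\|g_x\|)+o(1)$. Then Lemma 3.3, (4.3), and (4.9) with $\Psi=|\xi|$ give (b).

In the same way $\mathcal M(t_n)$ equals the limit of $\mathcal M$ for $u$, up to $O(\epsilon^2\|g\|\|g_x\|+\|g\|^2\|h\|_{H^1}^2)+o(1)$. The limits of $\mathcal M$ for $u_n$ and $u$ differ by
$$\frac12\int\Psi_n\,d(\mathfrak m_n-\mathfrak m),\qquad \Psi_n=|\cdot|*(\mathfrak m_n+\mathfrak m).$$
The Lipschitz constant of $\Psi_n$ is $O(\epsilon^2)$, and $\Psi_n(0)\lesssim\|h\|_{H^1}^2+\Gamma+\epsilon^2d_0+o(1)$. Then Lemma 3.4, (4.9) and (4.10) give (c).

Finally $P(u_n)\to P(u)+P(g)$. So (d) follows from the last formula in (4.3) and from (4.9) with $\Psi=\xi$. ∎

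**Corollary 4.4.** *Let $G=\|g_x\|+\|g\|^2\|h\|_{H^1}^2$. Then $\sigma_*+X+J\lesssim G$, and $K\lesssim G^2+d_0^2$ for every admissible $d_0$.*

*Proof.* Take $d_0=C_0(X+\sigma_*^2)+\gamma$ with $\gamma>0$ small. We have $\sigma_*\le K^{1/2}$ and $\sigma_*\lesssim\epsilon$. So (4.7), (b) and (c) give $X+J\lesssim\epsilon K^{1/2}+G+\gamma$. Then (a) gives $K\lesssim(G+\gamma)^2$. Letting $\gamma\to0$ proves the first claim. The second now follows from (a). ∎

*Proof of Theorem 4.1(2).* Take $g=0$. Then $X=\sigma_*=0$, so $p_n\to0$ and every $d_0\in(0,1]$ is admissible. By Lemma 4.2, $h_n\rightharpoonup h$. By (4.10), $\mu_n+\|h_n\|^2\to\mu+\|h\|^2$. Hence $\limsup\mu_n\le\mu$. Continuity of $\omega_+$ follows from $Q(\phi_{\omega_+})=Q(u)-\frac12\mathfrak m(\mathbb R)$. The argument applies to a subsequence of any given sequence, so (2) is proved. ∎

### §4.3 Low frequency estimates

At low frequencies the soliton acts like a Dirichlet wall. To use this, let $T^\pm f$ be the odd extension of $\chi_\pm(x)e^{-i\theta-ipx}f(x+y)$. Set
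$$v^\pm=T^\pm w_n,\qquad \tilde V(x)=V(y\pm|x|),\qquad \mathsf S=\operatorname{sgn}(x)\partial_x .$$
The operator $\mathsf S$ is antisymmetric on odd functions. By (2.3), $v=v^\pm$ solves
$$iv_t+v_{xx}\mp ic\,\mathsf Sv+(\tilde V-\Omega\mp\dot p|x|)v=f-\tilde VT^\pm\psi .\tag{4.11}$$
Here $f$ is odd, and
$$\|f\|_{L^{2,5}}+\|v\|_{L^{2,-2}}+\|v_x\|_{L^{2,-1}}\lesssim e':=e+C(h_0,d_0)/t .$$
Note that $\int_{I_n}e'^2\to X$.

**Lemma 4.5.** *Let $d_0\le d\le1$. Put $E_d^\pm=\|\Pi_dg_x\|^2$ on the side of the packet, and $E_d^\pm=0$ on the other side. Then $\operatorname{osc}_{I_n}\|v^\pm\|^2\lesssim X+o(1)$, and*
$$\limsup_n\,\sup_{I_n}\|\partial_x\Pi_dv^\pm\|^2\lesssim E_d^\pm+\kappa^2d_0^2+\epsilon^2(X+J)^2+d^{3/2}X .\tag{4.12}$$
*The same bound holds for $\limsup_n\int_{0<\pm(\xi-p_n)\le d}(\xi-p_n)^2|\hat f_n|^2d\xi$.*

*Proof.* We differentiate $\langle mv,v\rangle$, where $m=D^2\Pi_d^2$, and examine the terms of (4.11).

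*The source $f$.* Since $\int f=0$, we have $|mf(x)|\lesssim d^4\langle dx\rangle^{-3}e'$. Also
$$\int\langle dx\rangle^{-3}|v|\lesssim d^{-5/2}e',\qquad \int\langle dx\rangle^{-2}|v_x|\lesssim d^{-3/2}e'.\tag{4.13}$$
So $|\langle if,mv\rangle|\lesssim d^{3/2}e'^2$.

*The drift.* We have $2\langle\mathsf Sv,mv\rangle=\langle v_x,[\operatorname{sgn},m]v\rangle$. The kernel of this commutator is supported in $xx'<0$, so it is $O(d^3\langle dx\rangle^{-2}\langle dx'\rangle^{-2})$. The drift term is therefore $O(|c|\,d\,\epsilon e')$. Its integral is $\lesssim\sigma_*dX+o(1)\lesssim d^{3/2}X+o(1)$.

*The potentials.* They are real, so they enter only through their commutators with $\partial_x\Pi_d$. For this multiplier $c_m\lesssim1$. So they contribute at most
$$C\|\partial_x\Pi_dv\|\big(\|V_x\|\|v\|_\infty+\epsilon|\dot p|\big).$$
By (3.3) and (2.5), the integral of the last factor is $\lesssim\epsilon(J+X)+o(1)$.

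*The term with $\psi$.* Write
$$\langle i\tilde VT^\pm\psi,mv\rangle=\langle i[m,\tilde V]T^\pm\psi,v\rangle+\langle i\tilde VmT^\pm\psi,v\rangle.$$
The first summand is $o(1)$ in $L^1(I_n)$, by (3.3) and (3.4). Let $\psi'=m(D-p)1_{\pm D>0}\psi$. The wave $1_{\pm D>0}\psi$ decays rapidly outside $\pm x\ge4d_0t$. So the second summand equals
$$2\langle i\psi',Vr\rangle-2\langle i\psi',V\psi\rangle+O(t^{-2}).$$
This is $o(1)$ in $L^1(I_n)$, by Lemma 3.5(a) and the bound $|\langle i\psi',V\psi\rangle|\lesssim t^{-1}\nu^{2/3}$.

By (4.5), the value of $\langle mv,v\rangle$ at $t_n$ is $\lesssim E_d^\pm+\kappa^2d_0^2+o(1)$. This proves (4.12). For $m=1$ only the source and the term with $\psi$ appear, which gives the bound on $\|v\|^2$.

For the last claim fix $n$ and let $t\to\infty$. By §4.1 and (4.2),
$$\chi_\pm(\cdot-y)w_n=e^{it\partial_x^2}1_{\pm(D-p_n)>0}f_n$$
up to a term whose derivative $\partial_x-ip_n$ tends to 0 in $L^2$. In the moving frame, this wave and its reflection have asymptotically disjoint Fourier supports. So the integral in the statement is at most $\liminf_{t\to\infty}\|\partial_x\Pi_dv^\pm\|^2$. ∎

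**Proposition 4.6.** *There is a small $k>0$ such that the following holds for $\epsilon\ll k$ and all sufficiently small $\delta>0$, uniformly in $u$. Let $\hat g\in C_c^\infty((k,2k))$ and $\|g\|^2=\delta$, with the packet on the left. Then $X+J+\sigma_*^2\lesssim k\delta$, we have $p_n\approx k\delta$ for large $n$, and*
$$\limsup_n\int_{\xi>\sqrt\delta}|\hat h_n|^2\le\int_{\xi>\sqrt\delta}|\hat h|^2+C\delta^{3/4}.\tag{4.14}$$

*Proof.* Put $Y=X+J+k\delta$. By Corollary 4.4, $\sigma_*+Y\lesssim k\sqrt\delta$. So $d_0=CY$ is admissible for a fixed $C$, and for this choice $K\lesssim k^2\delta$.

We estimate $\Gamma^\pm$ by splitting according to the size of $|\xi-p_n|$. The region $|\xi-p_n|\le d_0$ contributes $O(\epsilon^2Y)$. The region $|\xi-p_n|\ge\sqrt k$ contributes $O(k^{3/2}\delta)$. On the dyadic shells in between we use Lemma 4.5. Here $E_d^+=0$, while $E_d^-\lesssim k^2\delta$ and $E_d^-=0$ for $d<k/2$. Summing,
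$$\Gamma^+\lesssim(\epsilon^2+k^{1/4})Y,\qquad \Gamma^-\lesssim(\epsilon^2+k^{1/4})Y+k\delta .$$
Insert this in Lemma 4.3(b) and (c). For small $k$ we obtain $Y\lesssim k\delta$. Thus $\Gamma^+\lesssim k^{5/4}\delta$, whereas $P(g)\ge k\delta/2$. Lemma 4.3(d) gives $p_n\gtrsim k\delta$, and (4.6) gives the upper bound.

The same summation over $\sqrt\delta/2\le d\le1$, with the bound on $K$ for higher frequencies, gives
$$\limsup_n\int_{\xi>\sqrt\delta}|\hat f_n|^2\lesssim\delta+\sum_d\big(\delta^2d^{-2}+\delta d^{-1/2}\big)\lesssim\delta^{3/4}.$$
The same integral for $h-h_0$ is $O(\delta)$. So the bound $C\delta^{3/4}$ holds also for $h_n-h$. Since $\hat h_n-\hat h\rightharpoonup0$ on $\xi>\sqrt\delta$, (4.14) follows. ∎

From now on $k$ is fixed, and constants may depend on it.

### §4.4 Proof of Theorem 4.1(3)

Since $\mu$ is nonnegative and upper semicontinuous, it is continuous at its zeros. Suppose now that $\mu=\mu(u_0)>0$. After a boost and a reflection we may assume $p_+=0$ and $\mu_-\ge\mu/2$.

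Take the solutions $u_n$ of Proposition 4.6. Fix a large number $\Lambda$, depending only on $\mu$, and put $d=d_0=\Lambda\delta$. This $d_0$ is admissible. We write $o_\delta(1)$ for quantities which tend to 0 when first $n\to\infty$ and then $\delta\to0$, with $\Lambda$ fixed. In particular $\kappa=o_\delta(1)$. We take $\delta$ so small that $2d<k$.

Let $v=v^-$ and $q=\Pi_dv$. By (4.12) and (4.5), for small $\delta$ and large $n$,
$$\sup_{I_n}\|q_x\|\lesssim\delta,\qquad \|q_x(t_n)\|=\delta\,o_\delta(1).\tag{4.15}$$
By (4.11),
$$iq_t+q_{xx}+ic\,\mathsf Sq+(\tilde V-\Omega+\dot p|x|)q=\Pi_df+\mathcal E,$$
$$\mathcal E=-[\Pi_d,\ ic\,\mathsf S+\tilde V+\dot p|x|]v-\Pi_d(\tilde VT^-\psi).$$
The kernel bound used for the drift, together with (4.13), gives $\|[\Pi_d,\mathsf S]v\|\lesssim e'/d$. For the other commutators we use $c_{\Pi_d}\lesssim1/d$. Since $\Pi((D-p)/d)\psi=0$, the last term of $\mathcal E$ equals $-[\Pi_d,\tilde V]T^-\psi+O(t^{-2})$. Altogether
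$$\|\mathcal E\|_{L^1(I_n,L^2)}\lesssim(X+J)/d+o(1)\lesssim\Lambda^{-1}.\tag{4.16}$$
Since $|\Pi_df|\lesssim d^2\langle dx\rangle^{-3}e'$, (4.13) also gives
$$\int|\Pi_df||q|\,dx\lesssim d^{-1/2}e'^2,\qquad \int|\Pi_df||q_x|\,dx\lesssim d^{1/2}e'^2 .\tag{4.17}$$

By (4.5) and §4.1, both $\|v(t_n)\|^2$ and $\|q(t_n)\|^2$ equal $2\mu_-+o_\delta(1)$. So Lemma 4.5, (4.16) and (4.17) give, on all of $I_n$,
$$\|q\|^2=2\mu_-+O(\Lambda^{-1})+o_\delta(1),\qquad \|v-q\|^2\le\|v\|^2-\|q\|^2\lesssim\Lambda^{-1}+o_\delta(1).\tag{4.18}$$

Consider the outward momentum $\mathcal P=\int\operatorname{sgn}(x)\,j(q)\,dx$. Since $q$ is odd,
$$\dot{\mathcal P}=2|q_x(t,0)|^2+\dot p\,\|q\|^2+\int\operatorname{sgn}(x)\tilde V_x|q|^2dx+2\langle\Pi_df+\mathcal E,\mathsf Sq\rangle .$$
We integrate the four terms over $I_n$.

- The first term is nonnegative.
- By (4.18) and $\int_{I_n}|\dot p|\lesssim\delta$, the second gives $2\mu_-p_n+\delta\,(O(\Lambda^{-1})+o_\delta(1))$.
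- In the third term, replace $q$ by $T^-r=v+T^-\psi$. Since $\rho V_x=\partial_x\Theta(\rho)$, an integration by parts shows that the result is $O(e^6)$. The error of the replacement is at most
$$C\|V_x\|\big(\|v-q\|\,\|r\|_\infty+\|\psi\|_\infty\big).$$
By (3.3), (4.18) and $J\lesssim\delta$, the third term gives $\delta\,(O(\Lambda^{-1/2})+o_\delta(1))$.
- By (4.15)–(4.17), the last term gives $\delta\,(O(\Lambda^{-1})+o_\delta(1))$.

By (4.15), $\mathcal P(t_n)=\delta\,o_\delta(1)$. As $t\to\infty$, $q$ equals $\Pi_dT^-e^{it\partial_x^2}f_n$ plus an odd function whose derivative tends to 0 in $L^2$. The latter does not contribute to $\mathcal P$, because $\mathsf S$ is antisymmetric. Hence $\limsup_{t\to\infty}|\mathcal P|\lesssim d\|f_n\|^2$.

Since $p_n\gtrsim\delta$, we conclude that for some constant $c_0>0$
$$C\Lambda\|f_n\|^2\ge c_0\mu-C\Lambda^{-1/2}-o_\delta(1).$$
Choose $\Lambda$ with $C\Lambda^{-1/2}\le c_0\mu/2$. Then $\|f_n\|^2\ge c_1-o_\delta(1)$, with $c_1>0$ independent of $\delta$.

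By Lemma 4.2, $\|h_n\|^2=\|h\|^2+\|f_n\|^2+o_\delta(1)$. So (4.10) gives
$$\mu_n\le\mu-c_1+o_\delta(1).$$
On the other hand $\|u_n(0)-u(0)\|_{H^1}\lesssim\sqrt\delta$. Thus $\mu$ is not continuous at $u_0$. This completes the proof of Theorems 4.1 and 1.1. ∎

## §5 Proof of Theorem 1.2

Suppose that $\mu=0$ on $\mathcal U_\epsilon$. Put $m_*=\epsilon^2/100$, and let $\xi_*>0$ be very small compared with $m_*^2$. For a solution with $p_+<\xi_*$, set
$$\mathcal W=\int_{p_+}^{\xi_*}|\hat h_+|^2d\xi.$$

First apply §4.2 to the ground state itself, so that $h=h_0=0$, with a packet on the right of mass $\|g\|^2=m_*$. By Corollary 4.4, for large $n$,
$$X+|p_n|+\|Dh_n\|\lesssim\|g_x\|.$$
By (4.4), $\int_{\xi>p_n}|\hat h_n|^2\ge m_*-C\|g_x\|$. Taking $\|g_x\|$ small enough, we get a solution $u^0$ with
$$\|u^0(0)-\phi_{\omega_0}\|_{H^1}<\epsilon/4,\qquad |p_+|<\xi_*/2,\qquad \mathcal W>m_*/2.$$

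Given $u^i$, put $\Delta_i=\xi_*-p_+(u^i)>0$. Apply Proposition 4.6 in the rest frame of $u^i$, with $\delta=\Delta_i^2$, and let $u^{i+1}$ be $u_n$ for a large $n$. By that proposition, (4.4), and $g_n\rightharpoonup0$,
$$\Delta_i-\Delta_{i+1}\approx\Delta_i^2,\qquad \mathcal W(u^{i+1})\ge\mathcal W(u^i)-C\Delta_i^{3/2},$$
$$\|u^{i+1}(0)-\phi_{\omega_0}\|_{H^1}^2\le\|u^i(0)-\phi_{\omega_0}\|_{H^1}^2+C\Delta_i^2 .$$
The $\Delta_i$ decrease to 0, and
$$\sum\Delta_i^{3/2}\lesssim\sum(\Delta_i-\Delta_{i+1})\Delta_i^{-1/2}\lesssim\xi_*^{1/2}\ll m_*.$$
So the construction continues indefinitely. All the data stay within $\epsilon/2$ of $\phi_{\omega_0}$, and $\mathcal W(u^i)>m_*/4$ for all $i$.

By (4.2) there is $T_i\ge i$ such that $u^i$ satisfies
$$\int_{2(\xi_*-\Delta_i)T_i}^{2\xi_*T_i}|r(T_i,x)|^2dx>m_*/4 .\tag{5.1}$$
The left side is continuous under weak $H^1$ convergence of the data. Indeed the flow is weakly continuous, by local compactness and uniqueness, and so are the parameters in (2.1). Taking $n$ large at each step, we can therefore arrange that all later solutions also satisfy (5.1).

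A weak limit point of the data $u^i(0)$ belongs to $\mathcal U_\epsilon$ and satisfies (5.1), with $\ge$, for every $i$. But it has $\mu=0$. So by (4.2) and $\Delta_i\to0$ the left side of (5.1) tends to 0. This is a contradiction. ∎

## Appendix A. Proof of Lemma 2.2

Let $H_0=\sigma_3(-\partial_x^2+\omega)$ and $\zeta=a_0+is$. For real $x\ne a_0$,
$$\frac1{2\pi}\,\mathrm{p.v.}\!\int_{\mathbb R}\frac{b(\zeta)}{x-\zeta}\,ds=b(x)1_{x>a_0}-\frac12b(\infty).$$
Apply this to $H_0$ and to $H$. For $H$ use the spectral theorem off the generalized kernel, and the finite dimensional calculus on it. Subtracting, the operator in the lemma equals
$$-\frac1{2\pi}\int_{\mathbb R}b(\zeta)(H-\zeta)^{-1}(H-H_0)(H_0-\zeta)^{-1}ds .$$
From its explicit kernel, $(H_0-\zeta)^{-1}$ maps $L^{2,k}$ to $H^{j,k}$ with norm $O(\langle s\rangle^{-1+j/2})$, for $j=0,1$ and every real $k$. The same holds for $(H-\zeta)^{-1}$. For large $|s|$ this follows from a Neumann series, and for bounded $s$ from the resolvent identity used twice. The potential $H-H_0$ maps $L^{2,-k}$ to $L^{2,k}$. So the integrand has norm $O(\langle s\rangle^{-3/2})$ from $L^{2,-k}$ to $H^{1,k}$. ∎

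## Appendix B. Proof of Lemma 2.3

The construction follows [CM2]. Let $\mathcal B=\mathcal A\cup\{\alpha:\alpha\cdot\lambda(\omega_0)<\omega_0\}$. This set is finite, and it contains every multi-index smaller than one of its elements. Let $\mathcal I$ be the ideal of smooth functions whose Taylor coefficient of $z^\alpha\bar z^\gamma$ vanishes whenever $\alpha+\gamma\in\mathcal B$. The elements of $\mathcal I$ are $O(|z||Z|)$.

We look for
$$\phi=\sum_{\alpha+\gamma\in\mathcal B}z^\alpha\bar z^\gamma\phi_{\alpha\gamma},\qquad \lambda_j(\omega,z)=\sum_\gamma\lambda_{j\gamma}|z^\gamma|^2,$$
with real coefficients, the terms of $\phi$ of degree at most 1 being prescribed. The coefficients of $\mathcal R$ satisfy
$$(\mathcal R_{\alpha\gamma},-\mathcal R_{\gamma\alpha})=\big(H-(\alpha-\gamma)\cdot\lambda\big)(\phi_{\alpha\gamma},\phi_{\gamma\alpha})+G_{\alpha\gamma},$$
with the additional term $-\lambda_{j\gamma}\xi_j$ when $\alpha-\gamma$ is the $j$-th basis vector. Here $G_{\alpha\gamma}$ is real, Schwartz, and determined by terms of lower degree.

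Write $\xi_j(-x)=\varsigma_j\xi_j(x)$. We argue by induction on the degree, keeping the parity of $\phi_{\alpha\gamma}$ equal to $\varsigma^{\alpha+\gamma}$. Up to exchanging $\alpha$ and $\gamma$, there are four cases.

- If $\alpha\in\mathcal A$ and $\gamma=0$, take $(\phi_{\alpha0},\phi_{0\alpha})=-(H-\Lambda_\alpha)^{-1}P_dG_{\alpha0}$, and set $G_\alpha=(1-P_d)G_{\alpha0}$.
- If $\alpha=\gamma$, solve $\mathcal R_{\alpha\alpha}=0$ by inverting $\mathcal L$ on real even functions.
- If $\alpha-\gamma$ is the $j$-th basis vector, choose $\lambda_{j\gamma}$ so that the Fredholm condition holds, and solve.
- In the remaining case $|(\alpha-\gamma)\cdot\lambda|<\omega$, by the minimality of the elements of $\mathcal A$. By (H5) this number is not an eigenvalue, so we can solve.

This gives $\mathcal R-\mathcal R_0\in\mathcal I$ and the statement on reflections.

It remains to normalize the momentum. Pairing $\mathcal R$ with $\phi_x$ gives
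$$\sum_ji\lambda_j(\omega,z)(z_j\partial_{z_j}-\bar z_j\partial_{\bar z_j})P(\phi)=\langle\mathcal R,\phi_x\rangle.$$
The right side belongs to $\mathcal I$, because $P_dG_\alpha=0$. The coefficients of $P(\phi)$ with $\alpha=\gamma$ vanish by the reflection symmetry. By induction and (H5), so do all the others with $\alpha+\gamma\in\mathcal B$. Hence $P(\phi)\in\mathcal I$.

Finally replace $\phi$ by $e^{-ixP(\phi)/Q(\phi)}\phi$. The momentum becomes zero, and $\mathcal R$ changes by an element of $\mathcal I$. ∎
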